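\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\gp}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[A Dimension Gap for Geometrically Infinite Actions]{A Sharp Dimension Gap for Geometrically Infinite Actions on Gromov Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finitely generated group with bounded torsion act properly and non-elementarily on a proper Gromov hyperbolic space. We prove that the action is geometrically infinite exactly when its non-conical limit set has Hausdorff dimension at least $2$ in a visual metric. For these groups this strengthens the uncountability theorem of C.~Yang and W.~Yang, and it extends a theorem of Mj--Yang beyond dimension three. The same proof settles Kapovich's conjecture that a finitely generated discrete group of isometries of $\mathbb H^n$ with critical exponent less than $2$ is geometrically finite. In both results the constant $2$ is optimal.
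\end{abstract}

\maketitle

\section{Introduction}

Consider a proper, non-elementary, isometric action of a group $G$ on a proper geodesic Gromov hyperbolic space $X$. We write $\Lambda G$ for the limit set and $\Lambda^{nc}G$ for the set of non-conical limit points. The action is \textit{geometrically finite} if all points of $\Lambda^{nc}G$ are bounded parabolic, and \textit{geometrically infinite} otherwise. A \textit{visual metric of parameter $\varepsilon$} is a metric on $\partial X$ comparable to $e^{-\varepsilon\gp{\cdot}{\cdot}{o}}$. Such metrics exist for all small $\varepsilon>0$, and for $\varepsilon=1$ when $X$ is $\mathrm{CAT}(-1)$.

Building on work of Bonahon \cite{Bon}, Bishop \cite{Bis} showed that geometrically infinite Kleinian groups have uncountably many non-conical limit points. Kapovich and Liu \cite{KL19} proved this in pinched negative curvature. C.~Yang and W.~Yang \cite{YY} proved that, in the generality above, uncountability of $\Lambda^{nc}G$ is equivalent to geometric infiniteness. Their characterization has since been carried over to convergence groups by C.~Yang \cite{CY} and by Ding and Zalloum \cite{DZ}.

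Our purpose is to replace cardinality by Hausdorff dimension. We say that $G$ has \textit{bounded torsion} if the orders of its finite subgroups are bounded. This holds for torsion-free groups, for subgroups of hyperbolic groups and, by Selberg's lemma, for finitely generated subgroups of $\mathrm{GL}_n(\mathbb C)$.

\begin{theorem}\label{thmA}
Let $G$ be a finitely generated group with bounded torsion, acting properly and non-elementarily on a proper geodesic Gromov hyperbolic space $X$. Give $\partial X$ any visual metric. Then the action is geometrically infinite if and only if $\dim_H\Lambda^{nc}G\ge 2$.
\end{theorem}

Thus $\Lambda^{nc}G$ is either countable or at least two-dimensional. For finitely generated geometrically infinite groups acting on $\mathbb H^3$, Kapovich and Liu \cite{KL20} showed that the dimension is positive, and Mj and Yang \cite{MY} showed that it equals $2$, using the structure theory of ends of hyperbolic $3$-manifolds. We know of no earlier positive lower bound that covers all such groups in $\mathbb H^4$.

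The proof also bounds the critical exponent $\omega(G)$ of the action.

\begin{theorem}\label{thmB}
Let $G$ and $X$ be as in Theorem~\ref{thmA}, and suppose that $\partial X$ has a visual metric of parameter $\varepsilon$. If the action is geometrically infinite, then $\omega(G)\ge 2\varepsilon$.
\end{theorem}

For $\mathbb H^3$ this follows from tameness and the work of Bishop and Jones \cite{BJ}. Kapovich \cite[Conjecture 10.17]{Kap} conjectured it for $\mathbb H^n$. Liu and Wang \cite{LW} recently obtained the lower bound $1$ for torsion-free groups acting on proper $\mathrm{CAT}(-1)$ spaces, and Hou \cite{Hou} extended that bound to accessible groups. Liu and Wang asked for the optimal constant \cite[Question 1.6]{LW}. Theorem~\ref{thmB} shows that it is $2$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item A finitely generated non-elementary discrete subgroup of $\mathrm{Isom}(\mathbb H^n)$ with critical exponent less than $2$ is geometrically finite. The same holds for torsion-free such groups acting on any proper $\mathrm{CAT}(-1)$ space.
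\item If a hyperbolic group acts properly and cocompactly on $X$, and $\dim_H\partial X<2$ for some visual metric, then all its finitely generated subgroups are quasiconvex.
\end{enumerate}
\end{corollary}

\begin{remark}
The fiber group of a closed fibered hyperbolic $3$-manifold is geometrically infinite and acts on $\mathbb H^3$, so neither bound can be raised. Finite generation cannot be dropped: \cite{KL20} contains a geometrically infinite Fuchsian group with $\dim_H\Lambda^{nc}G=0$.
\end{remark}

The idea of the proof is as follows. When the exponent is less than $2$, a H\"older function in the visual metric seen from a point $x$ has square-summable gradient along the Cayley graph. Points $x$ that leave every compact subset of the convex core yield almost orthogonal gradients. These lie in a Hilbert module of finite von Neumann dimension, which gives a contradiction. For Theorem~\ref{thmA} we control only the geodesics that stay far from the orbit, so the gradients must be cut off in a way that keeps them closed.

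Several ingredients come from earlier work. Boundary functions are a standard source of $\ell^p$-cocycles \cite{BP}. Dimension counts of a similar spirit underlie Sullivan's cusp finiteness theorem \cite{Sul} and Linnell's accessibility theorem \cite{Lin}. Our trees of group elements follow \cite{BJ,Bis,MY}, with an extension trick as in \cite{Yan}. Lemma~\ref{nonelem} reworks an argument of \cite[Section 3]{YY}. The potential function in Proposition~\ref{cochain} is modelled on the potential game of \cite{FSU}. In place of the Margulis lemma we use the theorem of Breuillard, Green and Tao \cite{BGT}.

The bound on torsion is used only in Proposition~\ref{thick}. We do not know whether it is needed.

\begin{question}
Do Theorems~\ref{thmA} and~\ref{thmB} hold for all finitely generated groups?
\end{question}

\subsection*{Structure of the paper}
Section~\ref{s2} fixes notation and collects four tools. In Section~\ref{s3} we bound $\dim_H\Lambda^{nc}G$ from below by the growth rate of certain deep elements of $G$. Section~\ref{s4} assumes that this rate is less than $2$ and finds points, arbitrarily far from the orbit, at which orbit counting is uniformly controlled. Section~\ref{s5} attaches a cochain and a flow to each such point and carries out the dimension count.

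\section{Preliminaries}\label{s2}

Throughout, $G$ acts properly and non-elementarily on $X$. We fix a basepoint $o$ and a visual metric $\rho$. After multiplying the metric of $X$ by $\varepsilon$, we assume that $\varepsilon=1$.

\subsection{Limit sets}
A point $\xi\in\Lambda G$ is \textit{conical} if a geodesic ray to $\xi$ returns at arbitrarily large times to some fixed neighborhood $N_R(Go)$. It is \textit{bounded parabolic} if its stabilizer has limit set $\{\xi\}$ and acts cocompactly on $\Lambda G\setminus\{\xi\}$. A subgroup is \textit{elementary} if it has at most two limit points.

We use the following standard facts \cite{Tuk,Bow}. The set $\Lambda G$ is perfect and $G$-minimal. A subgroup $H$ acts properly on $\partial X\setminus\Lambda H$. Virtually nilpotent subgroups, and stabilizers of nonempty finite subsets of $\partial X$, are elementary. An infinite elementary group has the same limit set as each of its infinite subgroups. If that limit set has two points, they are the fixed points of a hyperbolic element and are conical.

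For $A\subset G$ put
$$\omega(A)=\limsup_{L\to\infty}\tfrac1L\log\#\{g\in A:d(x,gy)\le L\}.$$
This does not depend on $x,y\in X$.

\subsection{Gromov hyperbolic geometry}
Choose $\delta\ge1$ such that triangles with vertices in $X\cup\partial X$ are $\delta$-thin, and such that for all $w\in X$ and $a,b,c\in X\cup\partial X$,
$$\gp acw\ge\min\{\gp abw,\gp bcw\}-\delta,\qquad |\gp abw-d(w,[a,b])|\le\delta .$$
For points of $X$ we have the identity
\begin{equation}\label{base}
\gp abw=\gp abx+d(x,w)-\gp awx-\gp bwx .
\end{equation}
Terms $O(1)$ depend only on $(X,G,o,\rho)$. The constants in $\lesssim$ and $\asymp$ may also depend on the exponents fixed in Section~\ref{s4} and on the generating set fixed in Section~\ref{s5}.

Let $W$ be the union of all geodesics with endpoints in $Go\cup\Lambda G$. Choose $W_0\subset W$ containing $o$ and projecting bijectively to a maximal $1$-separated subset of $W/G$. The \textit{vertex set} is the free $G$-set $V=G\times W_0$. We regard the vertex $(g,w)$ as located at $gw\in X$, and call the elements of $G\times\{o\}$ \textit{orbit vertices}. By properness and thinness of polygons:
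\begin{itemize}
\item a bounded set contains finitely many vertices, and the vertices at distance at most $R$ from $Go$ form finitely many orbits;
\item every geodesic with endpoints in $V\cup\Lambda G$ stays $O(1)$-close to $V$;
\item every vertex is $O(1)$-close to a line with endpoints in $\Lambda G$, and to a segment with endpoints in $Go$.
\end{itemize}
A \textit{string} from $a\in V$ to $b\in V$ is a sequence of vertices $a=v_0,\dots,v_n=b$, where $n=\lfloor d(a,b)\rfloor+1$ and, for $k<n$, $v_k$ is $O(1)$-close to the point of $[a,b]$ at distance $k$ from $a$.

The next lemma is the usual estimate for metric inversions; compare \cite{BHX}.

\begin{lemma}\label{gauge}
There is a $G$-equivariant family of symmetric functions $\rho_w:V\times V\to(0,\infty)$, $w\in V$, which satisfy the triangle inequality and $\rho_w(a,b)\asymp e^{-\gp abw}$.
\end{lemma}

\begin{proof}
For $a\in V$ choose $\hat a\in\Lambda G$ with $a$ at distance $O(1)$ from $[o,\hat a)$. The function
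$$\theta(a,b)=\rho(\hat a,\hat b)+e^{-d(o,a)}+e^{-d(o,b)}$$
satisfies the triangle inequality, and $\theta(a,b)\asymp e^{-\gp abo}$. By \eqref{base},
$$e^{-\gp abw}\asymp e^{-d(o,w)}I(a,b),\qquad\text{where }I(a,b)=\frac{\theta(a,b)}{\theta(a,w)\theta(b,w)}.$$
Take vertices $z_0,\dots,z_m$ with $m\ge1$ and $t:=\theta(z_0,w)\le\theta(z_m,w)$. If $\theta(z_i,w)\le2t$ for all $i$, then
$$\sum I(z_{i-1},z_i)\ge\theta(z_0,z_m)/4t^2\ge I(z_0,z_m)/4.$$
Otherwise
$$\sum I(z_{i-1},z_i)\ge\sum|\theta(z_{i-1},w)^{-1}-\theta(z_i,w)^{-1}|\ge 1/2t\ge I(z_0,z_m)/4.$$
So we may define $\rho_w(a,b)$ as the infimum of $\sum e^{-\gp{z_{i-1}}{z_i}{w}}$ over such chains from $a$ to $b$.
\end{proof}

Note that $\rho_w(a,b)\gtrsim e^{-d(w,a)}$, even if $a=b$, and that the two sides are comparable when $d(a,b)$ is bounded. We put $\diam_wE=\sup_{a,b\in E}\rho_w(a,b)$.

\subsection{Trees of group elements}
Fix $y\in X$ and numbers $B_k\ge100\delta$ and $L_k\ge100(B_k+B_{k+1})$ for $k\ge0$. Suppose that for each $k$ and each $g\in G$ we have a finite nonempty set $A_k(g)\subset G$ whose elements $a\ne a'$ satisfy
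\begin{equation}\label{treecond}
|d(y,ay)-L_k|\le B_k,\quad \gp{g^{-1}y}{ay}{y}\le B_k,\quad d(ay,a'y)\ge20(B_k+B_{k+1}).
\end{equation}
A \textit{branch} is a sequence with $g_0=1$ and $g_{k+1}=g_ka_k$, where $a_k\in A_k(g_k)$. Put $n_k=d(y,g_ky)$.

\begin{lemma}\label{tree}
\begin{enumerate}
\item We have $n_{k+1}\le n_k+L_k+B_k$. The points $g_ky$ converge to some $\zeta\in\Lambda G$, and $\gp{g_ky}{\zeta}{y}\ge n_k-2B_k$.
\item If two branches first differ at $g_k\ne g_k'$, then $g_my\ne g'_my$ for all $m\ge k$, and their limits satisfy $\gp{\zeta}{\zeta'}{y}\le n_k$.
\item Suppose $d(z_k,g_ky)\le B_k$ for all $k$. Then the part of $[y,\zeta)$ between the distances $d(y,z_k)$ and $d(y,z_{k+1})$ from $y$ is $O(1)$-close to $[z_k,z_{k+2}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{treecond}, $L_k-3B_k\le n_{k+1}-n_k\le L_k+B_k$ and $\gp{g_ky}{g_{k+1}y}{y}\ge n_k-B_k$. The numbers $n_k-B_k$ increase by at least $\delta$ at each step. Downward induction on $k$ therefore gives $\gp{g_ky}{g_my}{y}\ge n_k-B_k-\delta$ for $m\ge k$. This proves (1).

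In (2) we have $|n_k-n_k'|\le4B_{k-1}$, so $\gp{g_ky}{g_k'y}{y}\le\min\{n_k,n_k'\}-10B_k$. Let $(p,p')$ be $(g_my,g'_my)$ or $(\zeta,\zeta')$. Two applications of the four-point inequality give $\gp{p}{p'}{y}<n_k\le n_m$, and (2) follows.

For (3), note that $\gp{z_{k+2}}{\zeta}{y}\ge n_{k+2}-3B_{k+2}\ge d(y,z_{k+1})$. Hence a point in the given part of the ray is $O(1)$-close to a point $p\in[y,z_{k+2}]$ with $d(y,p)\ge d(y,z_k)$. By thinness of the triangle $(y,z_k,z_{k+2})$, $p$ is $2\delta$-close to $[z_k,z_{k+2}]$.
\end{proof}

\subsection{Two tools from group theory}

\begin{theorem}[{\cite[Corollary 1.7]{BGT}}]\label{bgt}
For every $K$ there is $K'$ such that a finite nonempty subset $A$ of a group with $\#(AA)\le K\#A$ is covered by at most $K'$ right cosets of a virtually nilpotent subgroup.
\end{theorem}

The following lemma expresses the fact that equivariant operators do not raise von Neumann dimension. We write $\mathbf 1_i$ for the unit vector supported at the identity in the $i$-th summand of a power of $\ell^2(G)$.

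\begin{lemma}\label{vn}
Let $T:\ell^2(G)^m\to\ell^2(G)^n$ be a bounded operator commuting with left translations, and let $v_1,\dots,v_n$ be nonzero vectors in its image. Then $\sum_i|(v_i,\mathbf 1_i)|^2/\|v_i\|^2\le m$.
\end{lemma}

\begin{proof}
The partial isometry $J$ in the polar decomposition of $T$ commutes with $G$, and $JJ^*v_i=v_i$. So $|(v_i,\mathbf 1_i)|\le\|v_i\|\,\|J^*\mathbf 1_i\|$. Moreover
\[\sum_i\|J^*\mathbf 1_i\|^2=\sum_{i,k,g}|(\mathbf 1_i,Jg\mathbf 1_k)|^2=\sum_{i,k,g}|(g^{-1}\mathbf 1_i,J\mathbf 1_k)|^2=\sum_k\|J\mathbf 1_k\|^2\le m.\qedhere\]
\end{proof}

\section{Deep Elements and Non-conical Points}\label{s3}

From now on the action is geometrically infinite. We fix a point $\xi\in\Lambda^{nc}G$ that is not bounded parabolic. This section uses neither finite generation nor bounded torsion.

\subsection{Depth}
The \textit{depth} of $x\in X$ is $f(x)=d(x,Go)$. For $a,b\in X\cup\partial X$, let $\kappa(a,b)$ be the infimum of $f$ over all geodesics from $a$ to $b$, with $\kappa(a,a)=\infty$ if $a\in\partial X$. The function $\kappa$ is $G$-invariant. Thinness of triangles gives
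\begin{equation}\label{ultra}
\kappa(a,c)\ge\min\{\kappa(a,b),\kappa(b,c)\}-\delta,\qquad \kappa(a,z)\ge\kappa(a,b)-d(z,[a,b])-\delta .
\end{equation}
For $R\in\mathbb R$ define
$$V_R=\{v\in V:\kappa(v,\xi)\ge R\},\qquad G_R=\{g\in G:\kappa(\xi,g\xi)\ge R\}.$$
These sets decrease with $R$, and they equal $V$ and $G$ when $R\le0$. Since $f\to\infty$ along any ray to $\xi$, no $V_R$ is empty. The following rules are immediate from \eqref{ultra}. We will often use them without comment.

\begin{lemma}\label{rules}
\begin{enumerate}
\item $1\in G_R=G_R^{-1}$, $G_RG_R\subset G_{R-\delta}$ and $G_RV_R\subset V_{R-\delta}$.
\item If $v,gv\in V_R$, then $g\in G_{R-\delta}$.
\item If $v,v'\in V_R$, then $\kappa(v,v')\ge R-\delta$, and all vertices within distance $t$ of $[v,v']$ lie in $V_{R-t-O(1)}$.
\item If $v\in V_R$ and $d(v,gv)\le t$, then $g\in G_{R-t-O(1)}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{nonelem}
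No $G_R$ is contained in an elementary subgroup.
\end{lemma}

\begin{proof}
We first show that $\kappa(\xi,\eta)$ is unbounded for $\eta\in G\xi\setminus\{\xi\}$. Suppose that it is always less than $R$, and let $R'$ be much larger than $R$. For each such $\eta$ choose a line $[\xi,\eta]$ on which $f$ drops below $R$. Let $z_\eta$ be its first point of depth $R'$, coming from $\xi$. Then $\kappa(z_\eta,\xi)\ge R'-O(1)$. Choose $h_\eta\in G$ with $d(o,h_\eta z_\eta)=R'$.

If $d(h_\eta z_\eta,h_{\eta'}z_{\eta'})\le1$, then $\kappa(h_\eta\xi,h_{\eta'}\xi)\ge R'-O(1)>R$. Hence $h_{\eta'}^{-1}h_\eta$ lies in the stabilizer $P$ of $\xi$. As $X$ is proper, the points $z_\eta$ lie in the $P$-translates of a bounded set. So $G\xi\setminus\{\xi\}\subset PK$ for a compact set $K\subset\Lambda G\setminus\{\xi\}$.

The set $G\xi\setminus\{\xi\}$ is dense in $\Lambda G$, so $P$ is infinite. Since $\xi$ is not conical, $\Lambda P=\{\xi\}$. Thus $PK$ is closed in $\Lambda G\setminus\{\xi\}$, and by density it is the whole of that set. So $\xi$ is bounded parabolic, a contradiction.

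We obtain $g_n$ with $g_n\xi\ne\xi$ and $\kappa(\xi,g_n\xi)\to\infty$. In particular $g_n\xi\to\xi$. Suppose that an elementary group $H$ contains some $G_R$, and hence almost all $g_n$. Then $\xi\in\Lambda H$, since $H$ acts properly off $\Lambda H$. But then $\Lambda H$ contains infinitely many of the points $g_n\xi$, which is impossible.
\end{proof}

\begin{corollary}\label{extension}
For every $R$ there are a finite set $F\subset G_R$ and a number $B$ such that for all $w,w'\in X$, some $h\in F$ satisfies $\gp{w}{hw'}{o}\le B$.
\end{corollary}

\begin{proof}
If not, exhaust $G_R$ by finite sets, let $B\to\infty$, and pass to a limit. This gives $w,w'\in\partial X$ with $hw'=w$ for all $h\in G_R$. Since $1\in G_R$, we get $w=w'$. So $G_R$ fixes $w$, contrary to Lemma~\ref{nonelem}.
\end{proof}

\subsection{Construction of escaping rays}

\begin{proposition}\label{dim}
We have $\dim_H\Lambda^{nc}G\ge\inf_R\omega(G_R)$.
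\end{proposition}

\begin{proof}
Let $0<t<t'<\inf_R\omega(G_R)$. For each $j\in\mathbb N$ choose $y_j\in V_j$, and a set $F_j\subset G_j$ as in Corollary~\ref{extension}. Choose an increasing sequence $B^j\ge100\delta$ such that $B^j$ exceeds the constant of that corollary, the distance $d(o,y_j)$, and $1+d(o,ho)$ for all $h\in F_j$.

For arbitrarily large $L$, at least $e^{t'L}$ elements $a\in G_j$ satisfy $L-1<d(o,ao)\le L$. Given $g\in G$, replace each of them by a product $ha$ with $h\in F_j$ and $\gp{g^{-1}o}{hao}{o}\le B^j$. Then pass to a subset whose orbit points are $40B^{j+1}$-separated. These two steps reduce the cardinality by a factor independent of $L$ and $g$. So for a suitable $L=L^j\ge200B^{j+1}$ we obtain sets $A^j(g)\subset G_{j-\delta}$, each with at least $e^{t(L^j+B^j)}$ elements.

Let $j(k)\to\infty$ be nondecreasing, with jumps of size at most $1$. Apply Lemma~\ref{tree} with $y=o$ and $(A_k,B_k,L_k)=(A^{j(k)},B^{j(k)},L^{j(k)})$. Put $T_k=\sum_{i<k}(L_i+B_i)\ge n_k$. We let $j(k)$ grow so slowly that $T_{k+1}/T_k\to1$.

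For a branch, put $z_k=g_ky_{j(k)}$. Both $g_k^{-1}z_k$ and $g_k^{-1}z_{k+2}$ lie in $V_{j(k)-O(1)}$, so $\kappa(z_k,z_{k+2})\to\infty$. By Lemma~\ref{tree}(3), $f\to\infty$ along $[o,\zeta)$. Thus the limit $\zeta$ is non-conical.

Choose each $a_k$ uniformly at random, and let $\mu$ be the law of $\zeta$. An initial segment $(g_0,\dots,g_k)$ has probability at most $e^{-tT_k}$. By Lemma~\ref{tree}(2), branches with different such segments have limits at $\rho$-distance at least $ce^{-T_k}$, for a constant $c>0$. Hence a Borel set of diameter $\ell\in[ce^{-T_{k+1}},ce^{-T_k})$ has $\mu$-measure at most
$$e^{-tT_k}\le(\ell/c)^{tT_k/T_{k+1}}.$$
The mass distribution principle gives $\dim_H\Lambda^{nc}G\ge t$.
\end{proof}

\section{Thick Points}\label{s4}

Fix a constant $B\ge100\delta$ that is large compared with the terms $O(1)$. Put $r=300B$, and fix $\Delta$ large compared with $r$. Until Subsection~\ref{end} we work under the following hypothesis.

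\medskip
\noindent\textbf{Small Growth (SG) Assumption.} There is $s_0\in(1,2)$ such that either
$$\text{(I)}\ \ \dim_H\Lambda^{nc}G<s_0,\qquad\text{or}\qquad\text{(II)}\ \ \omega(G)<s_0 .$$

In case (I), Proposition~\ref{dim} provides $R_0\ge0$ with
\begin{equation}\label{small}
\omega(G_{R_0})<s_0 .
\end{equation}
In case (II) we put $R_0=-7\Delta$, and \eqref{small} holds again. Set $R_k=R_0+k\Delta$, and fix exponents
$$s_0<s<2\alpha<2 .$$
For $x,y\in V$ define
\begin{gather*}
S(y,L)=\{g\in G:d(y,gy)\le L\},\qquad n(y)=\#S(y,r),\\
N(x,L)=\#\bigl(G_{R_2}\cap S(x,L)\bigr),\qquad Q(x)=\sup_{y\in V_{R_1}}n(y)e^{-2sd(x,y)} .
\end{gather*}
If $y\in V_{R_1}$, then $S(y,r)\subset G_{R_0}\cap S(x,2d(x,y)+r)$. By \eqref{small}, the supremum defining $Q(x)$ is therefore finite and attained. Clearly
\begin{equation}\label{Qlip}
Q(x')\le e^{2sd(x,x')}Q(x).
\end{equation}

\subsection{Orbit counting}
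We first show that a large set of deep elements must point mostly in one direction.

\begin{lemma}\label{conc}
Let $y\in V_{R_1}$ and $L\ge200B$. Let $A\subset G_{R_1}$ satisfy $|d(y,ay)-L|\le B$ for all $a\in A$. Then there is $w\in X$ such that $\gp{w}{ay}{y}>B$ for all but at most $n(y)e^{s_0(L+B)}$ elements $a\in A$.
\end{lemma}

\begin{proof}
Suppose not. Then for each $g\in G$, more than $n(y)e^{s_0(L+B)}$ elements $a\in A$ satisfy $\gp{g^{-1}y}{ay}{y}\le B$. Since $r\ge40B$, we can select at least $e^{s_0(L+B)}$ of them such that the points $ay$ are $40B$-separated. Apply Lemma~\ref{tree} with $B_k=B$ and $L_k=L$. It produces at least $e^{s_0m(L+B)}$ distinct elements $g_m\in S(y,m(L+B))$.

Part (3) of that lemma, with $z_k=g_ky$, shows that $f\ge R_1-O(1)$ on $[y,\zeta)$. By part (1), $g_my$ is $(2B+\delta)$-close to this ray. Hence $g_my\in V_{R_1-2B-O(1)}$, and so $g_m\in G_{R_0}$. This contradicts \eqref{small}.
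\end{proof}

\begin{lemma}\label{one}
For $x\in V_{R_2}$ and $L\ge0$ we have $N(x,L)\lesssim Q(x)e^{sL}$.
\end{lemma}

\begin{proof}
For $L\le r$ use $n(x)\le Q(x)$. By summing a geometric series, it then suffices to bound the symmetric set $A_0=\{g\in G_{R_2}:L-1<d(x,gx)\le L\}$ for $L\ge r$. We construct symmetric sets $A_0\supset A_1\supset\cdots$ such that $\gp{gx}{hx}{x}\ge t$ for all $g,h\in A_t$.

Suppose that $A_t\ne\varnothing$ has been constructed and $t\le L/2$. There is a vertex $y_t\in V_{R_1}$ that is $O(1)$-close to the point at distance $t$ from $x$ on $[x,hx]$, for every $h\in A_t$. Applying this to both $h$ and $h^{-1}$ gives
$$d(y_t,hy_t)=L-2t+O(1).$$
If $L-2t<200B$, then $\#A_t\le n(y_t)$, and we stop.

Otherwise, apply Lemma~\ref{conc} to $y_t$ and $A_t$ to obtain a point $w$. Let $A_{t+1}$ consist of those $h\in A_t$ for which both $\gp{w}{hy_t}{y_t}$ and $\gp{w}{h^{-1}y_t}{y_t}$ exceed $B$. Then $\#(A_t\setminus A_{t+1})\lesssim n(y_t)e^{s_0(L-2t)}$. For $g,h\in A_{t+1}$, the inequality $d(gx,hx)\le d(gy_t,hy_t)+2t+O(1)$ yields
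$$\gp{gx}{hx}{x}\ge t+\gp{gy_t}{hy_t}{y_t}-O(1)\ge t+B-O(1)\ge t+1,$$
as required. Since $n(y_t)\lesssim Q(x)e^{2st}$ and $s>s_0$, we conclude that
\[\#A_0\lesssim Q(x)\sum_{t\le L/2}e^{2st+s_0(L-2t)}\lesssim Q(x)e^{sL}.\qedhere\]
\end{proof}

\begin{lemma}\label{two}
For $x,y\in V_{R_2}$ and $L\ge0$, the set $A=\{g\in G_{R_3}:L-1<d(x,gy)\le L\}$ satisfies $\#A\lesssim\sqrt{(1+L)Q(x)Q(y)}\,e^{sL}$.
\end{lemma}

\begin{proof}
Fix an integer $t\in[0,L]$, and consider the pairs $(g,h)\in A\times A$ with $t\le\gp{gy}{hy}{x}<t+1$. The element $k=g^{-1}h$ lies in $G_{R_2}\cap S(y,2L-2t)$. Moreover $g^{-1}x$ is within $t+O(1)$ of the midpoint of $[y,ky]$. So if $(g',h')$ gives the same $k$, then $g'g^{-1}\in G_{R_2}\cap S(x,2t+O(1))$. By Lemma~\ref{one}, the number of such pairs is at most
$$N(y,2L-2t)\,N(x,2t+O(1))\lesssim Q(x)Q(y)e^{2sL}.$$
Now sum over $t$.
\end{proof}

\subsection{The main proposition}

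\begin{proposition}\label{thick}
If $G$ has bounded torsion, there is $M$ such that every $V_R$ contains a vertex $x$ with $Q(x)\le M$.
\end{proposition}

Call $y\in V_{R_1}$ a \textit{peak} of $x$ if $n(y)e^{-2sd(x,y)}\ge\vartheta Q(x)$. Using \eqref{Qlip}, we choose the constant $\vartheta\in(0,1)$ so that a vertex realizing $Q(x')$ is a peak of $x$ whenever $x$ and $x'$ are consecutive on a string. By \eqref{Qlip} again, every peak $y$ satisfies
\begin{equation}\label{peak}
Q(y)\le n(y)/\vartheta .
\end{equation}
The next lemma shows that when $Q(x)$ is large, the peaks of $x$ are deep.

\begin{lemma}\label{deeppeak}
For every $R'\ge R_1$ there is $C(R')$ such that $n(y)e^{-2sd(x,y)}\le C(R')$ for all $x\in V_{R'+\Delta}$ and $y\in V_{R_1}\setminus V_{R'}$.
\end{lemma}

\begin{proof}
By \eqref{ultra}, $\kappa(x,y)<R'+\delta$. So there is a vertex $z\in V_{R_1-O(1)}$ at distance $O(1)$ from $[x,y]$ with $f(z)\le R'+O(1)$. The vertices of $V_{R_1-O(1)}$ with this depth bound lie in finitely many orbits, and we fix representatives among them. Then $z=hz_0$, where $z_0$ is a representative and $h\in G_{R_1-O(1)}$. Now
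$$h^{-1}S(y,r)h\subset G_{R_0}\cap S(z_0,2d(z,y)+r).$$
Since $d(z,y)\le d(x,y)+O(1)$, the lemma follows from \eqref{small}.
\end{proof}

\begin{lemma}\label{overlap}
There is a constant $r'\ge r$ such that any two peaks $y_1,y_2\in V_{R_3}$ of a vertex $x$ satisfy
$$I:=\#\bigl(S(y_1,r')\cap S(y_2,r')\bigr)\gtrsim Q(x).$$
\end{lemma}

\begin{proof}
Put $L=d(y_1,y_2)$ and assume $d(x,y_2)\le d(x,y_1)$, so that $\gp{x}{y_2}{y_1}\ge L/2$. Let $k$ be a constant to be chosen. If $L<2k$ and $r'\ge4k+r$, then $I\ge n(y_1)\ge\vartheta Q(x)$. So assume $L\ge2k$.

Let $z$ be a vertex $O(1)$-close to the point of $[y_1,y_2]$ at distance $k$ from $y_1$. Then $d(x,z)\le d(x,y_1)-k+O(1)$. Call $g\in S(y_1,r)$ \textit{good} if $d(y_2,gy_2)\ge2L-2k-r$. If $g$ is not good, then $\gp{y_2}{gy_2}{y_1}>k$, and hence $d(z,gz)=O(r)$. By Lemma~\ref{one} and \eqref{Qlip}, the number of such $g$ is at most
$$N(z,O(r))\lesssim Q(z)\le e^{2sd(x,z)}Q(x)\lesssim e^{-2sk}n(y_1),$$
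with constants independent of $k$. Fix $k$ so that at least half of $S(y_1,r)$ is good.

Consider the products $h=agb$ with $a,b\in S(y_2,r)$ and $g$ good. They lie in $G_{R_2}\cap S(y_2,2L+3r)$. The point $ay_1$ is within $O(k+r)$ of the midpoint of $[y_2,hy_2]$. Likewise $b^{-1}y_1$ is within $O(k+r)$ of the midpoint of $[y_2,h^{-1}y_2]$. For a suitable $r'=O(k+r)$, the element $h$ therefore determines each of $a$ and $b$ up to $I$ possibilities. By Lemma~\ref{one} and \eqref{peak},
$$\tfrac12n(y_1)n(y_2)^2\le I^2N(y_2,2L+3r)\lesssim I^2n(y_2)e^{2sL}.$$
On the other hand, $n(y_1)n(y_2)\ge\vartheta^2Q(x)^2e^{2sL}$, because both vertices are peaks of $x$. Hence $I\gtrsim Q(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thick}]
Put $R'=R_3+2r'$. Let $M>C(R')/\vartheta$ be large, in a way specified below and independent of $R$. Suppose that $Q>M$ on some $V_R$. We may assume $R\ge R'+\Delta$.

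Let $x\in V_R$. By Lemma~\ref{deeppeak}, every peak $y$ of $x$ lies in $V_{R'}$. So $S(y,2r')\subset G_{R_2}$, and Lemma~\ref{one} and \eqref{peak} give
$$\#S(y,2r')\lesssim n(y)\le\#S(y,r').$$
By Theorem~\ref{bgt}, $S(y,r')$ is covered by $K'$ right cosets of a virtually nilpotent subgroup $H$, where $K'$ does not depend on $x$, $y$ or $M$.

Let $H_1$ and $H_2$ be any two subgroups obtained in this way from peaks of $x$. By Lemma~\ref{overlap}, some coset of $H_1$ meets some coset of $H_2$ in $\gtrsim M/K'^2$ elements. For $M$ large this exceeds the order of every finite subgroup of $G$. Then $H_1\cap H_2$ is infinite, and so $\Lambda H_1=\Lambda H_2$. We denote this common set of one or two points by $\Xi(x)$.

Consecutive vertices of a string in $V_R$ have a common peak. Any two vertices of $V_{R+\Delta}$ are joined by a string in $V_R$. Hence $\Xi$ is constant on $V_{R+\Delta}$.

Finally, take $x\in V_{R+2\Delta}$ and $g\in G_{R+2\Delta}$, so that $gx\in V_{R+\Delta}$. If $y$ realizes $Q(x)$, then $gy\in V_{R_1}$, and so $Q(gx)\ge Q(x)$. The same argument with $g^{-1}$ gives equality. Thus $gy$ realizes $Q(gx)$, and $g\,\Xi(x)=\Xi(gx)=\Xi(x)$. So $G_{R+2\Delta}$ lies in the stabilizer of $\Xi(x)$, contrary to Lemma~\ref{nonelem}.
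\end{proof}

\section{A Dimension Count}\label{s5}

We keep the \textbf{SG Assumption} and now suppose that $G$ is finitely generated. Fix a finite symmetric generating set. Let $D$ bound the length of the steps of all strings and the displacement of $o$ by the generators. For a constant $D'\ge D$, an \textit{edge} is an ordered pair, and a \textit{triangle} is an ordered triple, of vertices at mutual distances at most $D'$. An edge is \textit{short} if its length is at most $D$. Chains are finite, have real coefficients, and carry the usual boundary operator.

The strings from $o$ to the two ends of a short edge stay within $D+O(1)$ of each other. We may therefore choose $D'$ so that \textit{every cycle of short edges is the boundary of a chain of triangles}.

By Lemma~\ref{gauge} and the properties of $V$, there is also a constant $c_0>0$ such that every $x\in V$ admits orbit vertices $a_x,b_x$ with $\rho_x(a_x,b_x)\ge3c_0$.

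\subsection{Construction of cochains}

\begin{lemma}\label{cover}
In case \textup{(I)}, for every $\eta>0$ there are finitely many sets $E_i\subset V$ that cover all but finitely many points of $V_{R_1}$ and satisfy $\sum_i(\diam_oE_i)^{s_0}<\eta$.
\end{lemma}

\begin{proof}
Let $Z\subset\Lambda G$ be the compact set of accumulation points of $V_{R_1}$, and fix $v\in V_{R_1}$. Each $\zeta\in Z$ is the endpoint of a ray from $v$ that is a limit of segments with endpoints in $V_{R_1}$. The vertices $O(1)$-close to this ray lie in $V_{R_1-O(1)}$.

If $\zeta$ is conical, infinitely many of these vertices lie in one orbit. So there is $z\in V$ such that the ray passes $O(1)$-close to $gz$ for infinitely many $g\in G_{R_0}$. For fixed $z$ and $g$, the endpoints of such rays form a set of diameter at most $C_ze^{-d(o,go)}$. By \eqref{small}, the conical points of $Z$ have $s_0$-dimensional Hausdorff measure zero. By (I), so do the non-conical points.

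Hence $Z$ is covered by finitely many open $\rho$-balls, with centers $\zeta_i$ and radii $\ell_i$, for which $\sum\ell_i^{s_0}$ is as small as we wish. Take $E_i=\{z\in V:e^{-\gp{z}{\zeta_i}{o}}\le C\ell_i\}$ for a large constant $C$.
\end{proof}

\begin{proposition}\label{cochain}
There is $c_1>0$ such that the following holds for all sufficiently large $R^*$. For each $x\in V_{R^*}$ there are a set $U$ with $V_{R_6}\subset U\subset V_{R_4}$ and a function $u:V\to[0,\infty)$ such that:
\begin{enumerate}
\item $|u(z)-u(z')|\le\rho_x(z,z')^\alpha$ and $u(z)\le\rho_x(a_x,z)^\alpha$;
\item $u(z)\ge c_1$ whenever $\rho_x(a_x,z)\ge c_0$;
\item if a triangle has all vertices of depth at least $R^*$ and is not contained in $U$, then $u$ is constant on those of its vertices that lie in $U$.
\end{enumerate}
\end{proposition}

We call a triangle \textit{deep} if all its vertices have depth at least $R^*$.

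\begin{proof}
In case (II) we have $V_{R_6}=V_{R_4}=V$, and we take $U=V$ and $u=\rho_x(a_x,\cdot)^\alpha$. So assume (I). In this proof, $C$ denotes constants that may depend on $R_0$, but not on $x$, on $R^*$, or on the number $\eta\in(0,1)$ chosen in Step 3.

\smallskip
\textit{Step 1: shadows.} For an orbit vertex $p$ put
$$r_p=e^{-d(x,p)},\qquad O_p(\lambda)=\{z\in V:\rho_x(z,p)\le\lambda r_p\}.$$
By Lemma~\ref{gauge}, $\log(\rho_x(z,p)/r_p)=d(p,[x,z])+O(1)$. So for any choice of numbers $\lambda_p\in[e^{R_5},2e^{R_5}]$, the set
$$U=V\setminus\bigcup_pO_p(\lambda_p)$$
satisfies $V_{R_6}\subset U\subset V_{R_4}$.

Let $\mathcal T_p$ be the family of deep triangles that meet both $V_{R_4}$ and $O_p(2e^{R_5})$. We claim that, for $R^*$ large in terms of $\eta$, there are finitely many sets $F_i\subset O_p(C)$ such that each member of $\mathcal T_p$ lies in some $F_i$, and
\begin{equation}\label{content}
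\sum_id_i^{s_0}\le\eta,\qquad\text{where } d_i=\diam_x(F_i)/r_p .
\end{equation}
We may assume $\mathcal T_p\ne\varnothing$. Then a segment from $x$ to $V_{R_4}$ passes within $C$ of $p$, so some $w\in V_{R_3}$ satisfies $d(w,p)\le C$. The vertices of $V_{R_3}$ of depth at most $C$ lie in finitely many orbits, and we fix representatives among them. Writing $w$ as a translate of a representative gives $h\in G_{R_2}$ with $d(ho,p)\le C$. Note that $h^{-1}V_{R_4}\subset V_{R_1}$.

Take the sets $E_i$ of Lemma~\ref{cover}, and let $R^*$ exceed the depths of the finitely many uncovered points. Then each triangle in $\mathcal T_p$ meets some $hE_i$. Let $F_i$ be the union of those that meet $hE_i$. We have $F_i\subset O_p(C)$ and $\diam_pF_i\le C\diam_oE_i$. By \eqref{base}, $\rho_x\le Cr_p\rho_p$ on $O_p(C)$. So \eqref{content} holds once the sum in Lemma~\ref{cover} is small enough.

\smallskip
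\textit{Step 2: the function.} The values of $\rho_x(\cdot,p)/r_p$ on $F_i$ span a closed interval $J_i$ of length at most $d_i\le1$. Since $1+\alpha>s_0$,
$$\int_{\mathbb R}\sum_{i:\,\lambda\in J_i}d_i^\alpha\,d\lambda\le\sum_id_i^{1+\alpha}\le\eta .$$
As $e^{R_5}\ge1$, we can choose $\lambda_p$ with $\sum_{i:\lambda_p\in J_i}d_i^\alpha\le\eta$. We call the sets $F_i$ with $\lambda_p\in J_i$ the \textit{free sets} of $p$. Thus
\begin{equation}\label{free}
\sum_{F\text{ a free set of }p}(\diam_xF)^\alpha\le\eta r_p^\alpha .
\end{equation}
A deep triangle that meets both $U$ and its complement meets both $O_p(\lambda_p)$ and its complement for some $p$. It belongs to $\mathcal T_p$, and so it lies in a free set.

Say that a step from $z$ to $z'$ costs $0$ if the two vertices lie in a common free set, and costs $\rho_x(z,z')^\alpha$ otherwise. Let $u(z)$ be the infimum of the total costs of finite sequences of vertices from $a_x$ to $z$. Then (1) and (3) hold.

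\smallskip
\textit{Step 3: the lower bound.} Since $\alpha<1$, we can fix $\beta\in(0,1/100)$ such that $J=\lfloor1/(10\beta)\rfloor$ satisfies $J\beta^\alpha\ge2$. Put $\ell_k=\beta^kc_0/3$ and $\mathsf B_k(z)=\{z':\rho_x(z,z')\le\ell_k\}$.

Consider the orbit vertices $p$ with $\ell_{k+1}\le r_p<\ell_k$ for which $O_p(C)$ meets a given ball $\mathsf B_k(z)$. By Lemma~\ref{gauge}, any two of them are at distance at most $C+2\log(1/\beta)$ in $X$. So their number is bounded by a constant $\nu\ge1$ that is independent of $x$, $z$, $k$ and $\eta$. We now fix $\eta=\beta^\alpha/\nu$. We take $R^*$ so large that $\rho_x(a_x,a_x)\le\ell_0$, and that $r_p<\ell_0$ for all $p$.

We prove (2) with $c_1=\ell_1^\alpha/2$. Suppose that a sequence $\pi$ from $a_x$ to a vertex at $\rho_x$-distance at least $c_0$ from $a_x$ has cost less than $c_1$. Then no ball $\mathsf B_k(z)$ contains $\pi$. Call the two-point set of a step with positive cost a \textit{paid set}. Its diameter is at most twice the $\rho_x$-length of the step.

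Let $\Phi_k(z)$ be the sum of $(\diam_xE)^\alpha$ over the sets $E$ that meet $\mathsf B_k(z)$ and are either paid sets or free sets of some $p$ with $r_p\ge\ell_k$. We claim that for every $k$ there is $z\in\pi$ with
\begin{equation}\label{potential}
\rho_x(z,z)\le\ell_k\qquad\text{and}\qquad\Phi_k(z)\le\ell_{k+1}^\alpha .
\end{equation}
This is the desired contradiction, because $\pi$ is finite and $\rho_x$ is positive.

For $k=0$ take $z=a_x$. Now suppose that \eqref{potential} holds for $k$. Then every paid or free set that meets $\mathsf B_k(z)$ has diameter at most $\ell_{k+1}$. For the sets counted in $\Phi_k(z)$ this follows from \eqref{potential}, and for the others from \eqref{free}. Following $\pi$ from $z$ until it leaves $\mathsf B_k(z)$, we therefore find $z^1,\dots,z^J\in\pi$ with
$$5j\ell_{k+1}\le\rho_x(z,z^j)\le(5j+1)\ell_{k+1},\qquad\rho_x(z^j,z^j)\le\ell_{k+1}.$$
The balls $\mathsf B_{k+1}(z^j)$ lie in $\mathsf B_k(z)$, and a set of diameter at most $\ell_{k+1}$ meets at most one of them. Using \eqref{free}, we get
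$$\sum_{j=1}^J\Phi_{k+1}(z^j)\le\Phi_k(z)+\nu\eta\ell_k^\alpha\le2\ell_{k+1}^\alpha\le J\ell_{k+2}^\alpha .$$
So some $z^j$ satisfies \eqref{potential} for $k+1$.
\end{proof}

For $x\in V_{R^*}$ define a function on edges by
$$\chi_x(z,z')=\begin{cases}u(z')-u(z)&\text{if }z,z'\in U,\\0&\text{otherwise,}\end{cases}$$
and extend it linearly to chains. By Proposition~\ref{cochain}(3), $\chi_x$ \textit{vanishes on the boundary of every deep triangle}. By part (1),
\begin{equation}\label{decay}
|\chi_x(z,z')|\lesssim e^{-\alpha d(x,z)},\qquad\text{and }\ \chi_x(z,z')=0\ \text{ unless }z\in V_{R_4}.
\end{equation}

\subsection{Construction of flows}
Let $x\in V_{R^*}$. Join $a_x$ to $b_x$ by a path of orbit vertices in the Cayley graph. For $t\in[0,3c_0]$, let $p(t)$ be the first vertex of this path with $\rho_x(a_x,p(t))\ge t$. Since the steps of the path are bounded,
$$|\rho_x(a_x,p(t))-t|\lesssim e^{-d(x,p(t))}.$$
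Fix a string from $x$ to each vertex of the path. Let $\gamma_t$ be the string to $p(t)$, stopped at its first vertex $q(t)$ of depth at most $R_7$. Such a vertex exists because $R_7\ge0$. All vertices of $\gamma_t$ lie in $V_{R_6}$. Since $q(t)$ is $O(1)$-close to $[x,p(t)]$, we have
\begin{equation}\label{frost}
|\rho_x(a_x,q(t))-t|\lesssim e^{-d(x,q(t))}.
\end{equation}
Fix $\tau\in(0,c_0]$ with $(2\tau)^\alpha\le c_1/2$. We fix $R^*$ so large that the left side of \eqref{frost} is always at most $\tau$, and that $R^*\ge R_7+\Delta$. Regarding $\gamma_t$ as a chain of short edges, we define the finite chain
$$\phi_x=\int_{2c_0}^{2c_0+\tau}\gamma_t\,dt-\int_0^\tau\gamma_t\,dt .$$

\begin{lemma}\label{pairing}
Let $x,y\in V_{R^*}$ and $g\in G$. Then:
\begin{enumerate}
\item $\chi_x(\phi_x)\ge\tau c_1/2$;
\item $|\chi_x(g\phi_y)|\lesssim e^{-\alpha d(x,gy)}$, and $\chi_x(g\phi_y)=0$ unless $g\in G_{R_3}$.
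\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\gamma_t$ lies in $U$, we have $\chi_x(\gamma_t)=u(q(t))-u(x)$. By Proposition~\ref{cochain}, $u(q(t))\ge c_1$ for $t\ge2c_0$, and $u(q(t))\le c_1/2$ for $t\le\tau$.

(2) Here $\gamma_t$ and $q(t)$ refer to $y$. If $\chi_x(g\phi_y)\ne0$, then $g$ maps a vertex of $V_{R_6}$ into $V_{R_4}$, and so $g\in G_{R_3}$.

Put $x'=g^{-1}x$ and $m(t)=\gp{x'}{q(t)}{y}$. The $k$-th vertex $z_k$ of $\gamma_t$ satisfies $\gp{x'}{z_k}{y}\le\min\{k,m(t)\}+O(1)$. Hence
$$d(x',z_k)\ge d(x',y)-m(t)+|k-m(t)|-O(1).$$
Summing \eqref{decay} over $k$ gives $|\chi_x(g\gamma_t)|\lesssim e^{-\alpha d(x,gy)}e^{\alpha m(t)}$. Let $t_0=\rho_y(a_y,x')$. By \eqref{frost} and the triangle inequality,
$$|t-t_0|\lesssim e^{-d(y,q(t))}+\rho_y(q(t),x')\lesssim e^{-m(t)}.$$
So $e^{\alpha m(t)}\lesssim|t-t_0|^{-\alpha}$. Since $\alpha<1$, the integral of this function over $[0,3c_0]$ is bounded independently of $t_0$.
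\end{proof}

Let $\mathcal S$ be the set of edges whose endpoints both have depth at most $R^*+D'$. It is a finite union of free orbits $G\mathfrak e_1,\dots,G\mathfrak e_m$. The next lemma shows that every pairing $\chi_x(g\phi_y)$ can be computed on these $m$ orbits.

\begin{lemma}\label{factor}
\begin{enumerate}
\item For each $y\in V_{R^*}$ there is a chain $\psi_y$ supported in $\mathcal S$ such that $\chi_x(g\phi_y)=\chi_x(g\psi_y)$ for all $x\in V_{R^*}$ and $g\in G$.
\item For each $x\in V_{R^*}$ and each $k$, the function $g\mapsto\chi_x(g\mathfrak e_k)$ lies in $\ell^2(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The chain $\partial\phi_y$ is a combination of vertices $q(t)$ with total coefficient zero. Each $q(t)$ is joined to $o$ by short edges of $\mathcal S$: follow a string to a nearest orbit vertex, and then the Cayley graph. So there is a chain $\psi'$ of short edges of $\mathcal S$ with $\partial\psi'=\partial\phi_y$.

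Write $\phi_y-\psi'=\partial\sigma+\partial\sigma'$, where $\sigma$ consists of deep triangles and $\sigma'$ of triangles that are not deep. Then $\psi_y=\psi'+\partial\sigma'$ is supported in $\mathcal S$. Translates of deep triangles are deep, so $\chi_x(g\,\partial\sigma)=0$.

(2) Let $z$ be the first vertex of $\mathfrak e_k$. By Lemma~\ref{rules}(2), the elements $g$ with $gz\in V_{R_4}$ lie in a single right translate of $G_{R_0}$. Now use \eqref{decay}, \eqref{small} and $2\alpha>s_0$.
\end{proof}

\subsection{Completion of the proofs}\label{end}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
If the action is geometrically finite, then $\Lambda^{nc}G$ is countable \cite[Theorem 1.2]{YY}, and so it has dimension zero.

Suppose that the action is geometrically infinite and, with our normalization $\varepsilon=1$, that $\dim_H\Lambda^{nc}G<2$ or $\omega(G)<2$. Then the \textbf{SG Assumption} holds. By Proposition~\ref{thick}, there are vertices $x_1,x_2,\dots\in V_{R^*}$ with $Q(x_i)\le M$ and $f(x_{i+1})\ge f(x_i)+1$. In particular, $d(x_i,gx_j)\ge|i-j|$ for all $g\in G$.

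Fix $n$. For $j\le n$ write $\psi_{x_j}=\sum_{k,h}b_{jk}(h)\,h\mathfrak e_k$, which is a finite sum. Define $T:\ell^2(G)^m\to\ell^2(G)^n$ by
$$(Tw)_j(g)=\sum_{k,h}b_{jk}(h)\,w_k(gh).$$
This operator is bounded and commutes with left translations. By Lemma~\ref{factor}, it sends the vector $(g\mapsto\chi_{x_i}(g\mathfrak e_k))_{k\le m}$ to
$$v_i=\bigl(g\mapsto\chi_{x_i}(g\phi_{x_j})\bigr)_{j\le n}.$$
Lemma~\ref{pairing}(1) gives $(v_i,\mathbf 1_i)\ge\tau c_1/2$ for $i\le n$. Lemmas~\ref{pairing}(2) and~\ref{two} give
$$\|v_i\|^2\lesssim\sum_j\sum_{g\in G_{R_3}}e^{-2\alpha d(x_i,gx_j)}\lesssim M\sum_j\sum_{L\ge|i-j|}(1+L)^{1/2}e^{(s-2\alpha)L}.$$
Since $s<2\alpha$, we get $\|v_i\|^2\le C$ for a constant $C$ independent of $i$ and $n$. Lemma~\ref{vn} now yields
$$n\,\frac{(\tau c_1/2)^2}{C}\le m .$$
The number $m$ does not depend on $n$, so this fails for large $n$. Both theorems follow.
\end{proof}

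\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) is Theorem~\ref{thmB} with $\varepsilon=1$, together with Selberg's lemma in the case of $\mathbb H^n$.

For (2), elementary subgroups of a hyperbolic group are quasiconvex. A non-elementary finitely generated subgroup has bounded torsion, so it is geometrically finite by Theorem~\ref{thmA}. It has no parabolic points, because every infinite subgroup of a hyperbolic group contains a hyperbolic element. So all its limit points are conical, and this implies quasiconvexity \cite{Swe}.
\end{proof}

\end{document}
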